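\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sign}{\operatorname{sgn}}
\newcommand{\bx}{\langle x\rangle}
\newcommand{\by}{\langle y\rangle_\delta}
\renewcommand{\leq}{\leqslant}
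\renewcommand{\geq}{\geqslant}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\title{On the finite-energy solutions of the supercritical Lane-Emden equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $N\geq3$ and every $p>\frac{N+2}{N-2}$, the equation
\[
-\Delta u=|u|^{p-1}u\quad\text{in }\R^N
\]
has nontrivial compactly supported weak solutions in $H^1\cap L^{p+1}$. Hence the supercritical pure Neumann problem has weak solutions of every positive energy in every domain, and its least-energy level is zero and is not achieved. For the Dirichlet problem, it follows that Pohozaev's nonexistence theorem fails in the energy space for all supercritical exponents. For both boundary conditions we also construct weak solutions which are classical outside a compact set of dimension less than $N-2\frac{p+1}{p-1}$, and weak solutions which are unbounded in every open subset of the domain. The proofs use an iterative gluing scheme, whose building block is a rapidly oscillating wave with phase given by the nonlinear capacitary potential of a flat disc.
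\end{abstract}

\section{Introduction}

Let $N\geq3$, $p>1$, $2^*=\frac{2N}{N-2}$, and let $\Omega\subset\R^N$ be a smooth bounded domain. We consider the pure Neumann problem
\begin{equation}\label{N}
-\Delta u=|u|^{p-1}u\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega,
\end{equation}
together with the Dirichlet problem
\begin{equation}\label{Dir}
-\Delta u=|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.
\end{equation}
A \emph{weak solution} of \eqref{N} is a critical point in $H^1(\Omega)\cap L^{p+1}(\Omega)$ of
\[
I_p(u)=\frac12\int_\Omega|\nabla u|^2-\frac1{p+1}\int_\Omega|u|^{p+1},
\]
and a weak solution of \eqref{Dir} is a critical point in $H^1_0(\Omega)\cap L^{p+1}(\Omega)$. In both cases $I_p(u)=\frac{p-1}{2(p+1)}\int_\Omega|u|^{p+1}$, so nontrivial weak solutions have positive energy. The least-energy level of \eqref{N} is
\[
L_p:=\inf\{I_p(u):\ u\neq0\text{ is a weak solution of \eqref{N}}\}.
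\]

This level is achieved for $p<2^*-1$, see \cite{ST18}. For $p=2^*-1$ and $N\geq4$, Comte and Knaap \cite{CK91} found a solution by duality. Salda\~na and Tavares \cite{ST22} showed that it has least energy and that $p\mapsto L_p$ is continuous on $(1,2^*-1]$. They left open what happens for $p>2^*-1$, apart from radial solutions in annuli. Pistoia, Salda\~na and Tavares \cite{PST} later constructed solutions in balls and annuli for $N\geq4$ and $p$ slightly above $2^*-1$, and asked about domains without symmetries. For \eqref{Dir}, Pohozaev's identity \cite{Poh65} excludes nontrivial classical solutions when $p\geq2^*-1$ and $\Omega$ is starshaped. This conclusion extends to weak solutions under additional integrability assumptions, see \cite{Ota88} and Remark \ref{rem:threshold}.

In this paper we settle the existence of weak solutions, and of least-energy weak solutions, for all supercritical exponents and all domains. Our main result is the following.

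\begin{theo}\label{th:main}
Let $N\geq3$ and $p>1$. The equation $-\Delta u=|u|^{p-1}u$ has a nontrivial compactly supported weak solution $u\in H^1(\R^N)\cap L^{p+1}(\R^N)$ if and only if $p>2^*-1$. In this case $u$ can be chosen in $L^s(\R^N)$, for some $s=s(N,p)>p+1$, and of class $C^2$ outside a compact set of Hausdorff dimension at most $N-1$.
\end{theo}

By Calder\'on-Zygmund theory, this solution belongs to $W^{2,s/p}(\R^N)$ and satisfies the equation almost everywhere. After a rescaling it fits in any domain, where it satisfies both boundary conditions.

\begin{coro}\label{cor}
Let $\Omega\subset\R^N$, $N\geq3$, be a smooth bounded domain and let $p>1$.
\begin{enumerate}
\item If $p>2^*-1$, then for every $c>0$ there are infinitely many functions $u$ with $I_p(u)=c$ which are weak solutions of both \eqref{N} and \eqref{Dir}. In particular, $L_p=0$.
\item If $N\geq4$, then $L_p$ is achieved if and only if $p\leq2^*-1$.
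\item If $\Omega$ is starshaped, then \eqref{Dir} has a nontrivial weak solution if and only if $p\neq2^*-1$.
\end{enumerate}
\end{coro}

Thus the range of exponents in \cite{ST22} is optimal for the level $L_p$, which jumps to zero after the critical exponent. Part 3 says that, in the energy space, Pohozaev's theorem holds for the critical exponent only.

Because of unique continuation, the singular set of a compactly supported solution has to disconnect $\R^N$. If we give up compact support, the singular set can be made much smaller.

\begin{theo}\label{th:small}
Let $\Omega\subset\R^N$, $N\geq3$, be a smooth bounded domain and let $p>2^*-1$. Each of the problems \eqref{N} and \eqref{Dir} has a sequence of nontrivial weak solutions $u_n$ with $I_p(u_n)\to0$ and $u_n\in C^2(\overline\Omega\setminus\Sigma_n)$, where $\Sigma_n\subset\Omega$ is compact and
\[
\dim_{\mathcal H}\Sigma_n<N-2\,\frac{p+1}{p-1}.
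\]
\end{theo}

The number $N-2\frac{p+1}{p-1}$ is the upper bound for the dimension of the singular set of a \emph{stationary} weak solution, that is, one which is also critical for inner variations; see Pacard \cite{Pac93} and, for recent developments, \cite{FWZ}. So even this much regularity does not restore Pohozaev's theorem. In the opposite direction, there is no partial regularity at all without stationarity.

\begin{theo}\label{th:wild}
Under the assumptions of Theorem \ref{th:small}, there is a weak solution of both \eqref{N} and \eqref{Dir} which is essentially unbounded, from above and from below, in every nonempty open subset of $\Omega$.
\end{theo}

This is a counterpart, for a scalar semilinear equation, of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Riv95}, which are also obtained through infinitely many local modifications. For the Lane-Emden equation, the closest earlier constructions are the positive solutions of Mazzeo and Pacard \cite{MP96}. They are singular along submanifolds of codimension $n$ with $\frac n{n-2}<p<\frac{n+2}{n-2}$, and they do not belong to $L^{p+1}$. For very weak solutions with boundary singularities see \cite{dPMP07,AKW,SZ}. We know of no earlier nontrivial finite-energy solution with compact support.

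All our results concern weak solutions. We make no claim about the existence of everywhere classical solutions of \eqref{N} for supercritical $p$, or about the infimum of the energy among them.

\medskip

Let us describe the construction. Set $q=2\frac{p+1}{p-1}$ and $d=N-q$. Under the natural scaling of the equation, a ball of radius $\rho$ carries energy of order $\rho^d$, and $d>0$ exactly when $p$ is supercritical. We work with functions which solve the equation outside a family of disjoint balls, called defects, in which they are almost radial. The key step replaces a defect of radius $\rho$ by smaller ones with $\sum_j\rho_j^d\leq\rho^d/4$, without changing the function outside of it.

To do so, we continue the function inwards as an exact radial solution. This solution has infinite energy. It oscillates faster and faster near the centre, and its phase behaves like the fundamental solution of the $q$-Laplacian. Cutting it off creates an error whose cost is the flux of this phase, which does not decrease with the radius of the cut. We therefore replace the phase by the $q$-capacitary potential of a tiny flat disc. The waves arriving at the two faces of the disc fit together, so a cut is needed only around the rim, where the cost is arbitrarily small. Finally, a correction lemma turns all the errors into new defects.

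The expansion of the waves follows the modulation method of Whitham \cite{Whi65} and Luke \cite{Luk66}, and the absence of critical points of the phase comes from a theorem of Lewis \cite{Lew77}. The correction lemma replaces a density by concentrated charges on a fine Whitney decomposition, as in the atomic decompositions of Coifman and Rochberg \cite{CR80}.

\medskip

Section \ref{sec:defects} introduces defects and proves the correction lemma. Section \ref{sec:waves} constructs the oscillating approximate solutions and uses them to remove radial singularities. In Section \ref{sec:proofs} we carry out the iteration and prove the results stated above.

\section{Concentration of errors}\label{sec:defects}

The goal of this section is to move the error of an approximate solution into small balls, by means of a compactly supported correction. Unless stated otherwise, $p>2^*-1$ from now on.

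\subsection{Notation}

We write $f(t)=|t|^{p-1}t$, $E(u)=\Delta u+f(u)$, and
\[
a=\frac2{p-1},\qquad q=2a+2,\qquad d=N-q>0,\qquad \beta=N-2-a=d+a,\qquad b=\frac d{q-1}.
\]
Then $ap=a+2$, $a(p+1)=q$, $(q-1)(b+1)=N-1$ and $q(b+1)=N+b$. We fix an integer $m\geq4N^2/d$. For $\tau\in[d/2,d]$ we have $m\tau/\beta\geq2N$, and we set
\[
s(\tau)=\frac{N-\tau}{a}\geq s(d)=p+1.
\]
The letters $C,c$ denote positive constants depending only on $N$ and $p$; further dependences are indicated. The rescaling $u_{x_0,\rho}(y)=\rho^au(x_0+\rho y)$ satisfies
\begin{equation}\label{scaling}
E(u_{x_0,\rho})(y)=\rho^{a+2}E(u)(x_0+\rho y),\qquad \int|u|^{s(\tau)}=\rho^\tau\int|u_{x_0,\rho}|^{s(\tau)}.
\end{equation}

For an open set $D$, let $\cW(D)=\{u\in C^1(D):\Delta u\in L^\infty_{loc}(D)\}$. If $D$ is bounded, a \emph{correction in $D$} is a function in $\cW(\R^N)$ which vanishes outside $D$.

Let $\eps\in(0,1)$, to be fixed in Lemma \ref{lem:shell}. Given a ball $B=B_\rho(x_0)$, we write $\frac12B=B_{\rho/2}(x_0)$ and, with $\tilde u=u_{x_0,\rho}$,
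\[
[u]_B:=\|\tilde u\|_{C^1(\overline B_1)}+\|E(\tilde u)\|_{L^\infty(B_1)}+\frac1\eps\min_{c_1,c_2\in\R}\big\|\tilde u-c_1-c_2|y|^{2-N}\big\|_{C^1(\overline B_1\setminus B_{1/2})}.
\]
An at most countable family $\cB$ of balls, whose closures are pairwise disjoint and contained in $D$, is a \emph{system of defects of size $\sigma$} for $u\in\cW(D)$ in $D$ if
\[
E(u)=0\ \text{ a.e. in }D\setminus\bigcup_{B\in\cB}\tfrac12B\qquad\text{and}\qquad[u]_B\leq\sigma\ \text{ for all }B\in\cB.
\]
This notion is invariant under rescaling. We denote by $|\cB|_\tau$ the sum of the $\tau$-th powers of the radii.

Finally, a \emph{gauge} on a nonempty bounded open set $D$ is a pair $(r,\omega)$ with the following properties. The function $r:\R^N\to[0,\infty)$ is $1$-Lipschitz and $D=\{r>0\}$. The function $\omega:D\to(0,1]$ is continuous, $\omega/r^m$ is bounded, and
\[
8^{-m}\omega(x)\leq\omega(y)\leq8^m\omega(x)\qquad\text{whenever }x\in D,\ |x-y|\leq r(x)/2.
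\]
We use $r$ as a local length scale and $\omega$ as the relative size of the error at that scale.

\subsection{The correction lemma}

\begin{lemma}\label{lem:corr}
There are $C_0\geq1$ and $\kappa_0\in(0,1)$, depending only on $N$ and $p$, with the following property. Let $\eps,\sigma\in(0,1)$, $\kappa\in(0,\kappa_0]$, let $(r,\omega)$ be a gauge on $D$, and set $\lambda=(C_0\kappa^N\omega)^{1/\beta}$. Assume that
\begin{equation}\label{param}
C_0\sigma^{p-1}\leq\eps,\qquad C_0\lambda^{a+1}\leq\eps\ \text{ in }D,
\end{equation}
and that $v\in\cW(D)$ satisfies
\begin{equation}\label{hyp}
|v|+r|\nabla v|\leq\sigma r^{-a},\qquad|E(v)|\leq\sigma\omega r^{-a-2}\qquad\text{in }D.
\end{equation}
Then there are a correction $\xi$ in $D$ and a system of defects $\cB$ of size $\sigma$ for $v+\xi$ in $D$, locally finite in $D$, such that
\begin{equation}\label{cost0}
|\cB|_\tau+\int_D|\xi|^{s(\tau)}\leq C\kappa^{-N}\int_D\lambda^\tau r^{\tau-N}\qquad\text{for all }\tau\in[d/2,d].
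\end{equation}
\end{lemma}

The last integral is finite, because $\omega/r^m$ is bounded and $m\tau/\beta\geq2N$.

\begin{proof}
The constants $C$ below do not depend on $C_0$. We take $C_0$ large and then $\kappa_0$ small.

\smallbreak
\noindent 1) \emph{Cubes and balls.} Let $Q_j$ be the maximal dyadic cubes whose side $\ell_j$ and centre $x_j$ satisfy $\ell_j\leq\kappa r(x_j)$, and write $r_j=r(x_j)$, $\omega_j=\omega(x_j)$. These cubes form a locally finite partition of $D$, and $\kappa r_j/3\leq\ell_j\leq\kappa r_j$ by maximality. Set
\[
\lambda_j=\max\{\lambda(x_j),\,\varsigma\,\omega_j^{1/(2N)}\},\qquad\rho_j=\lambda_jr_j,\qquad B^j=B_{\rho_j}(x_j),\qquad\cB=\{B^j\}.
\]
Since $\sum r_j^N<\infty$ and $md/(4N)\geq N$, the series $\sum(r_j\omega_j^{1/(2N)})^{d/2}$ converges. We can therefore choose $0<\varsigma\leq\sup_D\lambda$ so small that
\begin{equation}\label{sumrho}
|\cB|_\tau\leq2\sum_j(\lambda(x_j)r_j)^\tau\leq C\kappa^{-N}\int_D\lambda^\tau r^{\tau-N}\qquad\text{for all }\tau\in[d/2,d].
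\end{equation}
We have $\lambda_j\leq\sup_D\lambda\leq(C_0\kappa^N)^{1/\beta}$ and $N>\beta$. Hence, for small $\kappa_0$,
\begin{equation}\label{lam}
\rho_j\leq\ell_j/4,\qquad C_0\lambda_j^a\leq1,\qquad C_0\lambda_j^{a+1}\leq\eps.
\end{equation}
Let $e_j=\sigma\omega_jr_j^{-a-2}$ and $M_j=e_j\ell_j^N$. The two lower bounds on $\lambda_j$ give
\begin{equation}\label{mass}
M_j\leq\frac{\sigma}{C_0}\rho_j^\beta,\qquad e_j\leq M_j\rho_j^{-N}\leq\varsigma^{-N}\sup_D\big(\omega^{1/2}r^{-a-2}\big)<\infty.
\end{equation}
With $t_j(x)=\rho_j+|x-x_j|$, define a weight $W$ on $D$ by
\[
W=e_j+\eps M_j\big(\ell_j^{-1}t_j^{1-N}+\rho_jt_j^{-N-1}\big)\qquad\text{in }Q_j,
\]
and let $\|g\|=\|g/W\|_{L^\infty(D)}$. The weight is bounded, $\int_{Q_j}W\leq CM_j$, and $W\leq Ce_j$ in $Q_j\setminus B_{\ell_j/4}(x_j)$.

\smallbreak
\noindent 2) \emph{A linear operator.} Let $\Gamma$ be the fundamental solution of $\Delta$ and let $\mu_j$ be the uniform probability density on $\frac12B^j$. Let $\chi_j\in C_c^\infty(B_{r_j/2}(x_j))$ be a standard cutoff equal to $1$ in $B_{r_j/4}(x_j)\supset Q_j$. For $\|g\|<\infty$ define
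\[
\hat g_j=\int_{Q_j}g,\qquad P_j=\Gamma*(g1_{Q_j}-\hat g_j\mu_j),\qquad Tg=\sum_j\chi_jP_j,\qquad\cR g=\sum_j\big(2\nabla\chi_j\cdot\nabla P_j+P_j\Delta\chi_j\big).
\]
Suppose that $\|g\|\leq1$. The source of $P_j$ has zero integral, has $L^1$-norm at most $CM_j$, and is bounded by $Ce_j$ outside $B_{\ell_j/4}(x_j)$. Thus
\[
|P_j(x)|+|x-x_j||\nabla P_j(x)|\leq CM_j\ell_j|x-x_j|^{1-N}\qquad\text{for }x\notin Q_j.
\]
Fix $x\in Q_i$. If $x\in\operatorname{supp}\chi_j$, then $r_j,\ell_j,e_j$ are comparable to $r_i,\ell_i,e_i$. There are at most $C\kappa^{-N}$ such indices. The sum of $\ell_j^N|x-x_j|^{1-N}$ over those with $j\neq i$ is at most $C\int_{|y|\leq Cr_i}|y|^{1-N}\,dy\leq Cr_i$. Consequently,
\begin{equation}\label{far}
|Tg-P_i|+r_i|\nabla(Tg-P_i)|\leq Ce_ir_i^2,\qquad|\cR g|\leq C\kappa e_i\qquad\text{in }Q_i.
\end{equation}
The formula for $W$ in $Q_i$, restricted to $B_{\sqrt N\ell_i}(x_i)$, defines a radially decreasing majorant of $|g|1_{Q_i}$. Its convolutions with $|x|^{2-N}$ and $|x|^{1-N}$ are largest at $x_i$, and the first one is at most $CM_i|x-x_i|^{2-N}$ by Newton's theorem. Computing the values at $x_i$, we obtain
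\begin{equation}\label{near}
|\Gamma*(g1_{Q_i})|\leq C(e_i\ell_i^2+M_it_i^{2-N}),\qquad|\nabla\Gamma*(g1_{Q_i})|\leq C(e_i\ell_i+\eps M_i\rho_i^{1-N})\qquad\text{in }Q_i.
\end{equation}
In particular,
\begin{equation}\label{Tg}
|Tg|\leq C(\omega_iX+Y)\ \text{ in }Q_i,\qquad\text{where }X=\sigma r_i^{-a},\quad Y=M_it_i^{2-N}\leq\sigma\rho_i^{-a}(\rho_i/t_i)^{N-2}.
\end{equation}
By \eqref{mass}, $Tg$ tends to zero at $\partial D$. Since $\sum M_j<\infty$, the series defining $Tg$ and the series of its Laplacians converge in $L^1(\R^N)$. Extending $g$ by zero, we get
\[
\Delta Tg=g+\cR g-\sum_j\hat g_j\mu_j\qquad\text{in }\mathcal D'(\R^N).
\]
The right-hand side is bounded, again by \eqref{mass}, so $Tg$ is a correction in $D$.

\smallbreak
\noindent 3) \emph{The nonlinear equation.} By \eqref{hyp}, $\|E(v)\|\leq C_1$ for some $C_1=C_1(N,p)$. On the ball $\|g\|\leq2C_1$ consider
\[
F(g)=-E(v)-\cR g-\big(f(v+Tg)-f(v)\big).
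\]
For $g,g'$ in this ball, \eqref{Tg} gives $|f(v+Tg)-f(v+Tg')|\leq C(X+Y)^{p-1}(\omega_iX+Y)\|g-g'\|$ in $Q_i$. Distinguishing the cases $Y\leq X$ and $Y\geq X$, and using $(N-2)(p-1)>3$, we find
\begin{align*}
(X+Y)^{p-1}(\omega_iX+Y)&\leq C(\omega_iX^p+X^{p-1}Y+Y^p)\\
&\leq C\sigma^{p-1}\big(e_i+M_i\ell_i^{-1}t_i^{1-N}+M_i\rho_it_i^{-N-1}\big)\leq C\frac{\sigma^{p-1}}\eps W.
\end{align*}
So $F$ has Lipschitz constant at most $C(\kappa+1/C_0)\leq\frac12$, and it has a fixed point $g$ in the ball. With $\xi=Tg$ and $u=v+\xi$,
\[
E(u)=-\sum_j\hat g_j\mu_j\quad\text{in }D,\qquad|\hat g_j|\leq CM_j.
\]

\smallbreak
\noindent 4) \emph{Conclusion.} In $B^i$ write $u=z-\hat g_i\Gamma*\mu_i$, where $z=v+(Tg-P_i)+\Gamma*(g1_{Q_i})$. Outside $\frac12B^i$, the function $\Gamma*\mu_i$ is a multiple of $|x-x_i|^{2-N}$. After rescaling $B^i$ to the unit ball, the $C^1$-norm of $\hat g_i\Gamma*\mu_i$ and the supremum of $|E(u)|$ are at most $CM_i\rho_i^{-\beta}\leq C\sigma/C_0$. Moreover, by \eqref{hyp} and \eqref{lam}--\eqref{near},
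\[
\rho_i^a|z|\leq C\sigma\Big(\lambda_i^a+\frac1{C_0}\Big)\leq\frac{C\sigma}{C_0},\qquad\rho_i^{a+1}|\nabla z|\leq C\sigma\Big(\lambda_i^{a+1}+\frac\eps{C_0}\Big)\leq\frac{C\eps\sigma}{C_0}.
\]
Hence $[u]_{B^i}\leq C\sigma/C_0\leq\sigma$. Finally, \eqref{Tg} and the inequalities $(N-2)s(\tau)>2N$ and $\kappa^N\omega_i\leq\lambda_i^\beta\leq\lambda_i^\tau$ give
\[
\int_{Q_i}|\xi|^{s(\tau)}\leq C(\kappa^N\omega_ir_i^\tau+\rho_i^\tau)\leq C\rho_i^\tau.
\]
Together with \eqref{sumrho}, this proves \eqref{cost0}.
\end{proof}

\subsection{Reduction to a radial singularity}

For a radial solution $U=U(t)$, $t=|x|$, of $E(U)=0$, set
\[
Z(t)=(z_1,z_2)=\big(t^aU(t),\,t^{a+1}U'(t)\big),\qquad H(z_1,z_2)=\frac{z_2^2}2+\frac{|z_1|^{p+1}}{p+1}.
\]

\begin{lemma}\label{lem:radial}
For every value of $Z(1)$, the solution $U$ exists on $(0,1]$. For almost every value of $Z(1)$, the curve $Z$ is unbounded on $(0,1]$. If $H(Z(1))\leq1$, then
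\begin{equation}\label{growth}
H(Z(t))\leq Ct^{-bq}\qquad\text{for }t\in(0,1].
\end{equation}
\end{lemma}
\begin{proof}
With a dot denoting the derivative with respect to $\ln(1/t)$, the equation reads
\[
\dot z_1=-az_1-z_2,\qquad\dot z_2=\beta z_2+f(z_1).
\]
Since $bq(\frac12+\frac1{p+1})=d=\beta-a$, we may define $c_0=\beta-\frac{bq}2=a+\frac{bq}{p+1}$. A direct computation gives
\[
(H+c_0z_1z_2)^{\textstyle\cdot}=bqH+c_0d\,z_1z_2.
\]
As $|z_1z_2|\leq CH^{1-1/q}$, the function $J=H+c_0z_1z_2+C'$ is comparable to $H+1$ if $C'$ is large, and $\dot J\leq bqJ+CJ^{1-1/q}$. Thus $(J^{1/q})^{\textstyle\cdot}\leq bJ^{1/q}+C$, which gives existence on $(0,1]$ and \eqref{growth}.

The vector field has constant divergence $d>0$. The set of points whose forward orbit stays in $\{H\leq n\}$ is compact and is mapped into itself by a flow which expands area. So it has measure zero for every $n$.
\end{proof}

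We call $U$ \emph{admissible} if $Z$ is unbounded on $(0,1]$ and $H(Z(t))\leq1$ for $t\in[\frac18,1]$. We also fix
\[
A=\{\tfrac14<|x|<1\},\qquad\varrho_A=\dist(\cdot,\R^N\setminus A),\qquad\zeta\in C_c^\infty(B_{3/4}),\quad0\leq\zeta\leq1,\quad\zeta=1\text{ in }B_{1/2}.
\]

\begin{lemma}\label{lem:shell}
There are $\eps,\sigma\in(0,1)$, depending only on $N$ and $p$ and satisfying $C_0\sigma^{p-1}\leq\eps$, with the following property. Let $u$ be of class $\cW$ near $\overline B_1$, with $E(u)=0$ in $B_1\setminus B_{1/2}$ and $[u]_{B_1}\leq2\sigma$. Then there are an admissible $U$, a correction $\xi$ in $A$, and a locally finite system of defects $\cB$ of size $\sigma$ for $\zeta U+(1-\zeta)u+\xi$ in $A$, such that
\[
|\cB|_d\leq\frac18,\qquad|\cB|_{d/2}+\int_A|\xi|^{s(d/2)}\leq C.
\]
\end{lemma}
\begin{proof}
Let $\sigma$ be small, with $C_0\sigma^{p-1}\leq\eps$. Until $\eps$ and $\sigma$ are fixed, constants do not depend on them. There is $\bar u=c_1+c_2|x|^{2-N}$, with $|c_1|+|c_2|\leq C\sigma$, at $C^1$-distance at most $2\eps\sigma$ from $u$ in $\overline B_1\setminus B_{1/2}$. By Lemma \ref{lem:radial}, there is a radial solution $U$ with unbounded $Z$ whose Cauchy data at $t=1$ differ from those of $\bar u$ by at most $\eps\sigma$. Gronwall's inequality gives
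\[
\|U-\bar u\|_{C^1(\overline B_1\setminus B_{1/8})}\leq C(\eps\sigma+\sigma^p)\leq C\eps\sigma,
\]
so $U$ is admissible. The function $v=\zeta U+(1-\zeta)u$ satisfies $|v|+|\nabla v|\leq C\sigma$ and $|E(v)|\leq C\eps\sigma$ in $A$, and $E(v)$ vanishes unless $\frac12\leq|x|\leq\frac34$. Hence \eqref{hyp} holds for the gauge $r=c\varrho_A$, $\omega=\eps\varrho_A^m$, if $c$ is small.

Let $\kappa$ be the largest number in $(0,\kappa_0]$ such that $C_0(C_0\kappa^N\eps)^{(a+1)/\beta}\leq\eps$. Then \eqref{param} holds, and Lemma \ref{lem:corr} gives $\xi$ and $\cB$ with
\[
|\cB|_d\leq C\kappa^{-N}(\kappa^N\eps)^{d/\beta}=C\eps(\kappa^N\eps)^{-a/\beta}.
\]
If $\kappa=\kappa_0$, this is $C\eps^{d/\beta}$. Otherwise $(\kappa^N\eps)^{1/\beta}=c\,\eps^{1/(a+1)}$, and the bound is $C\eps^{1/(a+1)}$. We fix $\eps$ so that both quantities are at most $\frac18$, and then we fix $\sigma$. The remaining estimate is \eqref{cost0} with $\tau=d/2$.
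\end{proof}

From now on $\eps$ and $\sigma$ are fixed. Since $\omega\leq1$, there is one value $\kappa=\kappa(N,p)$ for which \eqref{param} holds for all gauges. With this value, Lemma \ref{lem:corr} applies to every $v$ satisfying \eqref{hyp}, and gives
\begin{equation}\label{cost}
|\cB|_\tau+\int_D|\xi|^{s(\tau)}\leq C\int_D\omega^{\tau/\beta}r^{\tau-N}\qquad\text{for }\tau\in[d/2,d].
\end{equation}

\section{Removal of radial singularities}\label{sec:waves}

This section is devoted to the following result.

\begin{prop}\label{prop:cap}
For every admissible $U$ there is $\widehat U\in\cW(B_1)$, equal to $U$ outside $B_{1/4}$, which has a system of defects $\cB$ of size $\sigma$ in $B_{1/4}$ with
\[
|\cB|_d\leq\frac18,\qquad|\cB|_{d/2}+\int_{B_1}|\widehat U|^{s(d/2)}\leq C.
\]
The family $\cB$ is locally finite away from one sphere.
\end{prop}

We write $g=O_\infty(|x|^\mu)$ if $|D^jg(x)|=O(|x|^{\mu-j})$ as $|x|\to\infty$ for all $j\geq0$, and $\bx=1+|x|$.

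\subsection{The phase}

Recall that $2<q<N$. A function $\phi$ is $q$-harmonic if $\dive(|\nabla\phi|^{q-2}\nabla\phi)=0$ weakly; for example, $|x|^{-b}$ is $q$-harmonic in $\R^N\setminus\{0\}$. We use the comparison principle, Harnack's inequality and Wiener's criterion \cite{HKM}, and the interior H\"older estimates for the gradient \cite{Tol84}. We also need the following theorem of Lewis \cite{Lew77}, see also \cite{CS03}. \emph{If $K$ is a compact convex set with nonempty interior, there is a unique $\psi_K\in C(\R^N)$ which equals $1$ on $K$, is $q$-harmonic outside $K$, and tends to $0$ at infinity. It has convex superlevel sets, and outside $K$ it is smooth and has no critical points.}

Let $\D=\{x:\ x_N=0,\ |x|\leq1\}$, and let $\varrho(x)$ be the distance from $x$ to the rim $\{x_N=0,\ |x|=1\}$.

\begin{lemma}\label{lem:phase}
There are $\phi_\infty>0$ and a continuous function $\phi:\R^N\to[0,\phi_\infty)$, even in $x_N$ and vanishing exactly on $\D$, with the following properties.
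\begin{itemize}
\item[i)] In $\R^N\setminus\D$, the function $\phi$ is smooth, $q$-harmonic, and has no critical points. The same holds for $\sign(x_N)\phi$ near each point of $\D\cap\{\varrho>0\}$.
\item[ii)] $\phi=\phi_\infty-|x|^{-b}+O_\infty(|x|^{-b-1})$.
\item[iii)] There is $\alpha\in(\frac{q-2}{q-1},1)$ such that $|\nabla\phi|\leq C\varrho^{\alpha-1}$ for $0<\varrho\leq1$.
\end{itemize}
\end{lemma}
\begin{proof}
A half-hyperplane has positive $q$-capacity, so Wiener's criterion holds at every point of $\D$. Thus $\D$ has a continuous capacitary potential $\psi$. It equals $1$ on $\D$, is $q$-harmonic with values in $(0,1)$ outside $\D$, tends to $0$ at infinity, and is even in $x_N$. The function $\phi$ will be a positive multiple of $1-\psi$.

\smallbreak
\noindent i) If $K=\{\dist(\cdot,\D)\leq1/n\}$, then $\psi\leq\psi_K\leq\psi/\min_K\psi$. Hence $\psi$ is a uniform limit of functions with convex superlevel sets, and $\{\psi\geq t\}$ is a compact convex set with nonempty interior for each $t\in(0,1)$. Its potential is $\min\{1,\psi/t\}$, so Lewis's theorem gives the first assertion. Near a point of $\D\cap\{\varrho>0\}$, the odd reflection $\sign(x_N)(1-\psi)$ is $q$-harmonic and therefore $C^1$. Its normal derivative is positive, by comparison with a radial $q$-harmonic function in an annulus tangent to $\D$. Smoothness then follows from Schauder theory.

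\smallbreak
\noindent ii) We use Aleksandrov's reflection argument. If $|y|\geq|x|+2$, the hyperplane bisecting $x$ and $y$ separates $y$ from $B_1$. Comparing $\psi$ with its reflection in the half-space containing $y$, we get $\psi(y)\leq\psi(x)$. Let $\psi_-(t)$ and $\psi_+(t)$ be the minimum and the maximum of $\psi$ on $\partial B_t$, so that $\psi_+(t+2)\leq\psi_-(t)$. By comparison with multiples of $|x|^{-b}$, the function $t^b\psi_-(t)$ is nondecreasing and $t^b\psi_+(t)$ is nonincreasing for $t>1$. They therefore have a common limit $c_*>0$, and
\[
c_*(t+2)^{-b}\leq\psi_+(t+2)\leq\psi_-(t)\leq\psi_+(t)\leq\psi_-(t-2)\leq c_*(t-2)^{-b}\qquad\text{for }t>3.
\]
So $t^b\psi(t\,\cdot)-c_*|\cdot|^{-b}=O(1/t)$ on fixed annuli. By the interior gradient estimates, this difference tends to zero in $C^1$. The equation is then uniformly elliptic, and Schauder estimates give the rate $O(1/t)$ for all derivatives. We set $\phi=(1-\psi)/c_*$ and $\phi_\infty=1/c_*$.

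\smallbreak
\noindent iii) Write $x=(x',x_N)$ and $(|x'|-1,x_N)=\varrho(\cos\theta,\sin\theta)$, so that $\D$ corresponds to $\theta=\pm\pi$. For small $\varsigma>0$, let $\alpha=\frac{q-2}{q-1}+\varsigma^2$ and $P=\varrho^\alpha(1-\varsigma\theta^2/2)$. The angle between $\nabla P$ and $\nabla\varrho$ is $O(\varsigma)$, and the mixed entry of $D^2P$ in the polar frame is $O(\varsigma\varrho^{\alpha-2})$. Since $\alpha^2+(q-2)\alpha(\alpha-1)=O(\varsigma^2)$, we obtain
\[
\Delta P+(q-2)\frac{D^2P(\nabla P,\nabla P)}{|\nabla P|^2}=\varrho^{\alpha-2}\big(-\varsigma+O(\varsigma^2)+O(\varrho)\big).
\]
Thus $P$ is a positive supersolution in $\{\varrho<\varrho_0\}\setminus\D$ for small $\varsigma$ and $\varrho_0$, and $\phi\leq C\varrho^\alpha$ by comparison. In the ball $B_{\varrho(x)/2}(x)$, either $\phi$ or $\sign(x_N)\phi$ is $q$-harmonic, and the interior gradient estimate gives iii).
\end{proof}

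Let $\cM$ be the double cover of $\{\varrho>0\}$ obtained by gluing two copies of $\R^N\setminus\D$ crosswise along the open disc. It carries the Euclidean metric, and we denote by $\iota$ the exchange of the sheets. A function $g$ on $\cM$ is \emph{odd} if $g\circ\iota=-g$. We extend $\phi$ from the first sheet as an odd function. By Lemma \ref{lem:phase}, it is smooth and $q$-harmonic on $\cM$, and
\[
k:=|\nabla\phi|>0\quad\text{on }\cM.
\]

Fix $\eta\in(0,\frac14)$ and let $\cM_\eta=\{x\in\cM:\varrho(x)\geq\eta/2\}$. We denote by $S^\mu$ the class of smooth functions $g$ on $\cM_\eta$, with values in $\R$ or in a Banach space, such that on the first sheet
\[
g=g_\infty|x|^\mu+O_\infty(|x|^{\mu'})\qquad\text{for some }\mu'<\mu.
\]
Here the \emph{leading coefficient} $g_\infty$ does not depend on $x$ and may vanish. For instance, $\phi-\phi_\infty\in S^{-b}$ and $k^t\in S^{-t(b+1)}$ for all $t\in\R$. The linearization of the $q$-Laplacian at $\phi$ is the elliptic operator
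\[
\cA\psi=\dive\big(k^{q-2}\nabla\psi+(q-2)k^{q-4}(\nabla\phi\cdot\nabla\psi)\nabla\phi\big).
\]

\begin{lemma}\label{lem:linear}
If $\mu>0$ and $g\in S^{\mu+b-N}$ is odd, then $\cA\psi=g$ has an odd solution $\psi\in S^\mu$.
\end{lemma}
\begin{proof}
We have $k^{2-q}g\in S^{\mu-2}$. By Lemma \ref{lem:phase} ii), with $t=|x|$,
\[
k^{2-q}\cA=\cA_0+\sum_{|\gamma|=1,2}O_\infty(t^{|\gamma|-3})\partial^\gamma,\qquad\cA_0=(q-1)\Big(\partial_t^2+\frac{b+1}t\partial_t\Big)+\frac1{t^2}\Delta_{\mathbb S^{N-1}}.
\]
Since $\cA_0t^\mu=(q-1)\mu(\mu+b)t^{\mu-2}$, a multiple of $t^\mu$ removes the leading term of $k^{2-q}g$. The remainder $g_0$ is $O_\infty(t^{\mu'-2})$ for some $\mu'<\mu$. Increasing $\mu'$ slightly, we may assume that $(q-1)\mu'(\mu'+b)\neq l(l+N-2)$ for all integers $l\geq0$.

Then $\cA_0\psi_0=g_0$ has a solution $\psi_0=O_\infty(t^{\mu'})$ near infinity. Indeed, cut $g_0$ off for small $t$ and expand $t^{-\mu'}\psi_0$ in spherical harmonics. In the variable $\ln t$, one obtains equations with constant coefficients whose Green functions decay exponentially, uniformly in $l$. This gives a solution with $t^{-\mu'}\psi_0$ bounded in $L^2(\mathbb S^{N-1})$, and interior estimates give the pointwise bounds.

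After subtracting $\psi_0$, the remainder is $O_\infty(t^{\mu'-3})$. We repeat this step finitely many times, cut off the resulting functions so that they are supported near infinity, and extend them oddly. This reduces the problem to the case $k^{2-q}g=O_\infty(t^{-2-b/2})$.

The positive function $\Theta=(\phi_\infty^2-\phi^2)^{1/2}$ is comparable to $\bx^{-b/2}$ and satisfies $\cA\Theta=-(q-1)\phi_\infty^2k^q\Theta^{-3}$. Hence $|g|\leq-C_g\,\cA\Theta$ on $\cM_\eta$ for some constant $C_g$. The solutions of $\cA\psi=g$ in $\cM_\eta\cap\{|x|\leq n\}$ with zero boundary values are odd, by uniqueness, and satisfy $|\psi|\leq C_g\Theta$, by the maximum principle. Letting $n\to\infty$ and using Schauder estimates, we get an odd solution which is $O_\infty(t^{-b/2})$.
\end{proof}

\subsection{Oscillating approximate solutions}

Let $w$ be the even solution of $w''+f(w)=0$ which is positive in $(-\frac\pi2,\frac\pi2)$ and vanishes at $\pm\frac\pi2$. It satisfies $w(\theta+\pi)=-w(\theta)$. Consider the Banach spaces
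\[
\cY=\{V\in C(\R):\ V(\theta+\pi)=-V(\theta)\},\qquad\cX=\{V\in\cY\cap C^2(\R):\ V(\tfrac\pi2)=0\}.
\]
The zeros of $w$ are simple and every $V\in\cX$ vanishes there, so $\|V/w\|_\infty\leq C\|V\|_\cX$. Therefore $V\mapsto f(V)=f(w)(V/w)^p$ is a $C^\infty$ map from a neighbourhood of $w$ in $\cX$ to $\cY$, even if $f$ is not smooth.

Let $\cL=\partial_\theta^2+f'(w)$. The solutions of $\cL V=0$ are spanned by $w'$ and by the unbounded function $aw+\theta w'$, and $w'(\frac\pi2)\neq0$. By the Fredholm alternative,
\begin{equation}\label{iso}
\cL:\cX\to\Big\{g\in\cY:\ \int_0^\pi gw'=0\Big\}\quad\text{is an isomorphism.}
\end{equation}

\begin{lemma}\label{lem:wkb}
For $2\leq j<m$ there are odd functions $\phi_j\in S^{(j-1)b}$ and $\cX$-valued functions $V_j\in S^{jb-a(b+1)}$, with $V_j(-\theta,\iota x)=V_j(\theta,x)$, for which the following holds. For $h>0$, let
\[
\Phi=\phi+\sum_{j=2}^{m-1}h^j\phi_j,\qquad V=k^aw+\sum_{j=2}^{m-1}h^jV_j,\qquad u_h(x)=h^{-a}V\big(\Phi(x)/h,x\big).
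\]
Then $u_h\circ\iota=u_h$, so that $u_h$ is a $C^2$ function on $\{x\in\R^N:\varrho\geq\eta/2\}$. Wherever $h\bx^b\leq c_\eta$, it satisfies
\begin{equation}\label{wkb}
|u_h|\leq C(k/h)^a,\qquad|\nabla u_h|\leq C(k/h)^{a+1},\qquad|E(u_h)|\leq C_\eta(h\bx^b)^m(k/h)^{a+2}.
\end{equation}
\end{lemma}
\begin{proof}
For any $\Phi(x)$ and $V(\theta,x)$ we have $h^{a+2}E(u_h)(x)=\cE(\Phi(x)/h,x)$, where
\[
\cE=|\nabla\Phi|^2V_{\theta\theta}+f(V)+h\big(2\nabla\Phi\cdot\nabla V_\theta+V_\theta\Delta\Phi\big)+h^2\Delta V
\]
and $\nabla,\Delta$ act on $x$. By periodicity,
\begin{equation}\label{action}
\int_0^\pi\cE V_\theta\,d\theta=h\cJ,\qquad\cJ:=\dive\Big(\nabla\Phi\int_0^\pi V_\theta^2\,d\theta\Big)+h\int_0^\pi V_\theta\,\Delta V\,d\theta.
\end{equation}
For $\Phi=\phi$ and $V=k^aw$, the equation $\dive(k^{2a}\nabla\phi)=0$ gives $\cE=h^2\Delta(k^a)w$ and $\cJ=0$.

Let $j\geq2$ and suppose that the terms of order less than $j$ have been chosen, with the stated properties, so that
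\[
\cE=h^j\cE_j+O(h^{j+1}),\qquad\cJ=h^j\cJ_j+O(h^{j+1})
\]
for each $x$. By \eqref{action}, $\int_0^\pi\cE_jw'=0$, so \eqref{iso} allows us to define $\widehat V=-k^{-2}\cL^{-1}\cE_j$. We add $h^j\phi_j$ to $\Phi$ and $h^jV_j$ to $V$, where
\[
V_j=\widehat V+ak^{a-2}(\nabla\phi\cdot\nabla\phi_j)\,w.
\]
The coefficient of $h^j$ in $\cE$ becomes $\cE_j+k^2\cL V_j+2k^a(\nabla\phi\cdot\nabla\phi_j)w''$. It vanishes for every choice of $\phi_j$, because $a\cL w=2f(w)=-2w''$. Since $2a=q-2$, the coefficient of $h^j$ in $\cJ$ becomes
\begin{equation}\label{Jj}
\Big(\int_0^\pi w'^2\Big)\cA\phi_j+\cJ_j+2\dive\Big(k^a\nabla\phi\int_0^\pi w'\widehat V_\theta\,d\theta\Big).
\end{equation}

We check that Lemma \ref{lem:linear} applies. The functions $\cE_j$ and $\widehat V$ are invariant under $(\theta,x)\mapsto(-\theta,\iota x)$, so the last two terms in \eqref{Jj} are odd. The coefficients $\cE_j,\cJ_j$ are built from the earlier terms using powers of $k$, Laplacians, scalar products of gradients, and bounded multilinear maps in $\theta$. These operations preserve the classes $S^\mu$, with the obvious change of order, and each power of $h$ raises the order by $b$. Hence
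\[
\cE_j\in S^{jb-(a+2)(b+1)},\qquad\widehat V\in S^{jb-a(b+1)},
\]
and the last two terms in \eqref{Jj} belong to $S^{jb-(q-1)(b+1)-1}=S^{jb-N}$. Lemma \ref{lem:linear}, with $\mu=(j-1)b>0$, gives an odd $\phi_j\in S^{(j-1)b}$ for which \eqref{Jj} vanishes. Then $V_j$ also has the stated properties, and the induction continues.

After the step $j=m-1$, the coefficients of $1,h,\dots,h^{m-1}$ in $\cE$ vanish. On $\cM_\eta$ the function $k$ is comparable to $\bx^{-b-1}$, with constants depending on $\eta$. In particular, $\|h^jk^{-a}V_j\|_\cX\leq C_\eta(h\bx^b)^j$. Taylor's formula for $f$ at $w\in\cX$, together with the same count of orders, gives $\|\cE\|_\cY\leq C_\eta(h\bx^b)^mk^{a+2}$ for $h\bx^b\leq c_\eta$. The first two estimates in \eqref{wkb} follow, for small $c_\eta$, from
\[
\|k^{-a}V-w\|_\cX+k^{-1}|\nabla\Phi-\nabla\phi|+hk^{-a-1}\|\nabla V\|_\cX\leq C_\eta h\bx^b.\qedhere
\]
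\end{proof}

\subsection{Matching with the radial solution}

\begin{proof}[Proof of Proposition \ref{prop:cap}]
We use three parameters, none of which depends on $U$. First $\eta$ is chosen small, then a radius $R$ is chosen small depending on $\eta$, and finally $\vartheta_0$ is chosen large depending on $\eta$ and $R$. Until the last paragraph, the constants $C,c$ do not depend on these parameters.

\smallbreak
\noindent 1) \emph{Rescaling and the radial limit.} For $\vartheta\geq\vartheta_0$ let
\[
h=\phi_\infty/\vartheta,\qquad\delta=h^{1/b}\leq R/4,\qquad\by=\delta+|y|,\qquad U_h(y)=\delta^{-a}u_h(y/\delta).
\]
By Lemma \ref{lem:phase}, $k\leq G\bx^{-b-1}$ on $\cM_\eta$, where $G=C\eta^{\alpha-1}\geq1$. Set $\ell(y)=G^{-1}\by^{\,b+1}$. For $x=y/\delta$ we have $h\bx^b=\by^{\,b}$ and $k/(h\delta)\leq1/\ell$. So, at the points of $B_{2R}$ where $U_h$ is defined, \eqref{wkb} gives
\begin{equation}\label{Uh}
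|U_h|\leq C\ell^{-a},\qquad|\nabla U_h|\leq C\ell^{-a-1},\qquad|E(U_h)|\leq C_\eta\by^{\,mb}\,\ell^{-a-2}.
\end{equation}

Let $c_j\in\R$ and $v_j\in\cX$ be the leading coefficients of $\phi_j$ and $V_j$, let $v_0=b^aw$ and $v_1=0$, and define the radial functions
\[
\Psi(t)=-t^{-b}+\sum_{j=2}^{m-1}c_jt^{(j-1)b},\qquad Y_\vartheta(t)=\sum_{j=0}^{m-1}t^{jb-a(b+1)}\,v_j\big(\vartheta+\Psi(t)\big).
\]
On the first sheet, $\Phi(y/\delta)/h-\vartheta\to\Psi(|y|)$ in $C^1_{loc}(\R^N\setminus\{0\})$ as $\vartheta\to\infty$. In the same way $(h\delta)^{-a}h^jV_j(\cdot,y/\delta)\to|y|^{jb-a(b+1)}v_j$, where $V_0=k^aw$. Hence
\begin{equation}\label{conv}
U_h-Y_\vartheta\to0\quad\text{in }C^1_{loc}(\R^N\setminus\{0\})\qquad\text{as }\vartheta\to\infty.
\end{equation}
Since $Y_\vartheta$ is $2\pi$-periodic in $\vartheta$, passing to the limit along $\vartheta+2\pi n$ shows that it also satisfies the bounds \eqref{Uh} in $B_R\setminus B_{R/2}$.

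\smallbreak
\noindent 2) \emph{Choice of $\vartheta$.} Consider the closed curve $\gamma(\vartheta)=(R^aY_\vartheta(R),R^{a+1}Y_\vartheta'(R))$. With $\Lambda=bR^{-b}$ and $\theta=\vartheta+\Psi(R)$,
\[
\gamma(\vartheta)=\Big(\Lambda^a\big(w(\theta)+O_\eta(R^b)\big),\ \Lambda^{a+1}\big(w'(\theta)+O_\eta(R^b)\big)\Big).
\]
Note that $H(\Lambda^az_1,\Lambda^{a+1}z_2)=\Lambda^qH(z_1,z_2)$ and that $H(w,w')$ is a constant $H_0>0$. For small $R$, the curve $\gamma$ therefore has winding number $\pm1$ around the origin, and
\[
1<\tfrac12H_0\Lambda^q\leq H(\gamma)\leq2H_0\Lambda^q.
\]
Its winding number is thus nonzero around the points of $\{H\leq1\}$, and zero around the points of $\{H>2H_0\Lambda^q\}$.

Since $U$ is admissible, the curve $Z$ meets $\gamma$. Let $t_*$ be the largest $t\leq1$ with $Z(t)\in\gamma$, and choose $\vartheta\in[\vartheta_0,\vartheta_0+2\pi]$ with $Z(t_*)=\gamma(\vartheta)$. By admissibility, by \eqref{growth}, and by the maximality of $t_*$, respectively,
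\begin{equation}\label{tstar}
t_*<\tfrac18,\qquad t_*\leq CR,\qquad H(Z(t))\leq2H_0\Lambda^q\ \text{ for }t\in[t_*,1].
\end{equation}
The solution $U_*=U_{0,t_*/R}$ has the same Cauchy data as $Y_\vartheta$ on $\partial B_R$. By \eqref{tstar}, it satisfies the bounds \eqref{Uh} in $B_{2R}\setminus B_R$.

\smallbreak
\noindent 3) \emph{Gluing.} Let $\cT=\{y:\varrho(y/\delta)=\eta\}$, the boundary of a tube around the rescaled rim, and let $\ell_0=\ell(0)=G^{-1}\delta^{b+1}$. For large $\vartheta_0$ we have $\ell_0\leq\eta\delta$. Let
\[
\chi(y)=\chi_0\Big(\frac{\delta\varrho(y/\delta)-\eta\delta}{\ell_0}\Big),
\]
where $\chi_0$ is smooth, vanishes in $(-\infty,0]$ and equals $1$ in $[1,\infty)$. The transition layer of $\chi$ lies within distance $\ell_0$ of $\cT$. In this layer $\ell$ is comparable to $\ell_0$, and $|D^j\chi|\leq C\ell_0^{-j}$ for $j\leq2$. With $\zeta_R=\zeta(\cdot/R)$, define
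\[
v=\zeta_R\,\chi\,U_h+(1-\zeta_R)Y_\vartheta\ \text{ in }B_R,\qquad v=U_*\ \text{ in }B_{R/t_*}\setminus B_R.
\]
This function is of class $\cW$, and $E(v)=0$ outside $B_R$ and inside the tube. We estimate $E(v)$ in the transition layer by \eqref{Uh}. In $B_R\setminus B_{R/2}$, \eqref{conv} gives $E(v)=\zeta_RE(U_h)+(1-\zeta_R)E(Y_\vartheta)+o(1)$ as $\vartheta_0\to\infty$. Altogether, for large $\vartheta_0$,
\begin{equation}\label{vbounds}
|v|+\ell|\nabla v|\leq C\ell^{-a},\qquad|E(v)|\leq C\omega_*\ell^{-a-2}\qquad\text{in }B_{2R},
\end{equation}
where
\[
\omega_*(y)=\max\Big\{\Big(1+\frac{\dist(y,\cT)}{\ell_0}\Big)^{-m},\ C_\eta\by^{\,mb}\Big\}.
\]
For small $R$ we have $\omega_*\leq1$ and $\ell\leq R$ in $B_{2R}$, and $\ell$ is $1$-Lipschitz there.

Let $r_*=c\ell$, with $c\leq1$ so small that $r_*\leq\ell_0$ on $\cT$. On $D=B_{2R}$ set
\[
r=\min\{r_*,\,2R-|y|\},\qquad\omega=(r/r_*)^m\omega_*,
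\]
and let $r=0$ outside $D$. The functions $r$, $r_*$ and $\ell_0+\dist(\cdot,\cT)$ are $1$-Lipschitz and not smaller than $r$. So each of them differs in $B_{r(y)/2}(y)$ from its value at $y$ by a factor of at most $2$. As $\by^{\,mb}$ is a constant multiple of $r_*^{mb/(b+1)}$, the pair $(r,\omega)$ is a gauge. Since $r=r_*$ in $B_R$, \eqref{vbounds} implies \eqref{hyp} if $c=c(N,p)$ is small enough. Lemma \ref{lem:corr} gives a correction $\xi$ in $B_{2R}$ and a system of defects $\cB'$ for $v+\xi$ satisfying \eqref{cost}.

\smallbreak
\noindent 4) \emph{The size of the defects.} Since $m\tau/\beta\geq2N$, we have $\omega^{\tau/\beta}r^{\tau-N}\leq\omega_*^{\tau/\beta}r_*^{\tau-N}$. Using $\ell\geq\ell_0$ and $q(b+1)=N+b$, we get
\[
|\cB'|_d\leq C\ell_0^{-q}\int_{\R^N}\Big(1+\frac{\dist(y,\cT)}{\ell_0}\Big)^{-2N}dy+C_\eta\int_{B_{2R}}\by^{\,b-N}\,dy.
\]
The set $\{\dist(\cdot,\cT)\leq t\}$ has volume at most $Ct(\eta\delta+t)(\delta+t)^{N-2}$. Summing over $t=2^i\ell_0$, we bound the first integral by $C\ell_0\eta\delta^{N-1}$. Since $(q-1)(b+1)=N-1$, we have $\ell_0^{1-q}\delta^{N-1}=G^{q-1}$. Therefore
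\begin{equation}\label{gain}
|\cB'|_d\leq C\eta\,G^{q-1}+C_\eta R^b\leq C\eta^{1-(1-\alpha)(q-1)}+C_\eta R^b.
\end{equation}
The exponent of $\eta$ is positive, because $\alpha>\frac{q-2}{q-1}$.

Let $\widehat U=(v+\xi)_{0,R/t_*}$, and let $\cB$ be the dilation of $\cB'$ by the factor $t_*/R$. Then $\widehat U=U$ outside $B_{2t_*}\subset B_{1/4}$, and $\cB$ is locally finite away from $\partial B_{2t_*}$. As $t_*/R\leq C$, \eqref{gain} gives $|\cB|_d\leq\frac18$ if $\eta$ and then $R$ are small enough.

Now $\eta,R,\vartheta_0$ are fixed in terms of $N$ and $p$. Since $\vartheta\leq\vartheta_0+2\pi$, the length $\ell_0$ is bounded from below independently of $U$. Thus \eqref{vbounds} and \eqref{cost} give $|\cB'|_{d/2}+\int_{B_{2R}}|v+\xi|^{s(d/2)}\leq C$, and by \eqref{scaling} this bound survives the dilation. In $B_1\setminus B_{2t_*}$ we have $|U|\leq C|x|^{-a}$ by \eqref{tstar}. Since $a\,s(d/2)<N$, the proof is complete.
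\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The iteration}

The two previous sections combine into a single step which can be repeated.

\begin{prop}\label{prop:step}
There is $\tau=\tau(N,p)\in(d/2,d)$ with the following property. Let $B$ be a ball of radius $\rho$ and let $u$ be of class $\cW$ near $\overline B$, with $E(u)=0$ in $B\setminus\frac12B$ and $[u]_B\leq2\sigma$. Then there are a correction $\xi_B$ in $B$ and a system of defects $\cB$ of size $\sigma$ for $u+\xi_B$ in $B$ such that
\[
|\cB|_\tau\leq\frac12\rho^\tau,\qquad\int_B|\xi_B|^{s(\tau)}\leq C\rho^\tau.
\]
The family $\cB$ is locally finite away from three spheres, one of which is $\partial B$.
\end{prop}
\begin{proof}
By \eqref{scaling} we may assume that $B=B_1$. Take $U$ and $\xi$ from Lemma \ref{lem:shell} and $\widehat U$ from Proposition \ref{prop:cap}. Let $\xi_B=\zeta(\widehat U-u)+\xi$, which is bounded in $L^{s(d/2)}$ by a constant. The function $u+\xi_B$ equals $\widehat U$ in $B_{1/4}$ and $\zeta U+(1-\zeta)u+\xi$ in $A$. So the union $\cB$ of the two families is a system of defects for it in $B_1$, with $|\cB|_d\leq\frac14$ and $|\cB|_{d/2}\leq C$. By H\"older's inequality, $|\cB|_\tau\leq\frac12$ if $\tau$ is close enough to $d$.
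\end{proof}

We fix this $\tau$ and write $s=s(\tau)>p+1$.

\begin{prop}\label{prop:glue}
Let $v\in C^2(\overline B_2)$ satisfy $\|v\|_{C^2}\leq M$ and $E(v)=0$ outside $\{\frac12\leq|x|\leq\frac34\}$. Then $E(u)=0$ has a distributional solution $u$ in $B_2$ such that $u=v$ outside $A$ and $\|u\|_{L^s(B_2)}\leq C_M$. It is of class $C^2$ outside a compact set of Hausdorff dimension at most $N-1$.
\end{prop}
\begin{proof}
Condition \eqref{hyp} holds in $A$ for the gauge $r=c_M\varrho_A$, $\omega=\varrho_A^m$. By Lemma \ref{lem:corr} and \eqref{cost}, there is $u_0=v+\xi$ with a system of defects $\cB_0$, such that $|\cB_0|_\tau+\|u_0\|_s\leq C_M$. Given $u_n$ and $\cB_n$, we apply Proposition \ref{prop:step} in each $B\in\cB_n$, set
\[
u_{n+1}=u_n+\sum_{B\in\cB_n}\xi_B,
\]
and collect the new defects in $\cB_{n+1}$. Since $u_{n+1}$ is of class $\cW$ inside each $B\in\cB_n$, the process can be continued. We have
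\begin{equation}\label{iter}
|\cB_n|_\tau\leq2^{-n}|\cB_0|_\tau,\qquad\|u_{n+1}-u_n\|_s^s\leq C2^{-n}|\cB_0|_\tau.
\end{equation}
So $u_n$ converges in $L^s$ to a function $u$ with $\|u\|_s\leq C_M$, and $u=v$ outside $A$.

In a defect of radius $\rho$ the error has $L^1$-norm at most $C\rho^\beta$, and $\beta>\tau$. For $B\in\cB_n$,
\[
\Delta\xi_B=\big(E(u_{n+1})-E(u_n)-f(u_{n+1})+f(u_n)\big)1_B\qquad\text{in }\mathcal D'(\R^N),
\]
so $\sum_{B\in\cB_n}\|\Delta\xi_B\|_1<\infty$. By induction, the distribution $E(u_n)$ is an $L^1$ function which vanishes outside the balls of $\cB_n$, and $\|E(u_n)\|_1\leq C|\cB_n|_\beta\to0$. Since $f(u_n)\to f(u)$ in $L^1$, we conclude that $E(u)=0$.

By \eqref{iter}, the set $\bigcap_n\bigcup_{B\in\cB_n}B$ has zero $\mathcal H^\tau$-measure. Suppose that $x$ lies neither in this set, nor on $\partial A$, nor on one of the countably many spheres given by Proposition \ref{prop:step}. Let $n$ be the first index such that $x$ lies in no ball of $\cB_n$. By local finiteness, a neighbourhood of $x$ meets none of these balls. There $u=u_n$ is locally bounded, and hence $C^2$. So the compact set of points near which $u$ is not $C^2$ has dimension at most $N-1$.
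\end{proof}

Every distributional solution $u\in L^{p+1}_{loc}$ belongs to $H^1_{loc}$. Indeed, its mollifications $u^t$ satisfy
\[
\int\psi^2|\nabla u^t|^2\leq2\int\psi^2|u^t\Delta u^t|+4\int|u^t|^2|\nabla\psi|^2\qquad\text{for }\psi\in C_c^\infty,
\]
and $\Delta u\in L^{(p+1)/p}_{loc}$. By density, the equation can then be tested with any compactly supported function in $H^1\cap L^{p+1}$. In particular, if $u$ has compact support in $\Omega$, it is a weak solution of both \eqref{N} and \eqref{Dir}.

\subsection{Compactly supported solutions}

Let $U_0$ be the regular radial solution of $E(U_0)=0$ in $\R^N$ with $U_0(0)=1$.

\begin{proof}[Proof of Theorem \ref{th:main}]
If $p>2^*-1$, we apply Proposition \ref{prop:glue} to $v=\zeta U_0$ and extend the result by zero. This solution is supported in $\overline B_1$ and equals $U_0$ in $B_{1/4}$. If $p\leq2^*-1$, a compactly supported weak solution is bounded by the Brezis-Kato theorem \cite{BK79}, and therefore vanishes by unique continuation.
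\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
1) Let $u$ be the solution just constructed and let $e>0$ be its energy. The function $\rho^{-a}u((\cdot-x_0)/\rho)$ is a solution supported in $\overline B_\rho(x_0)$, with energy $\rho^de$. For $n\in\mathbb N$, define $\rho$ by $n\rho^de=c$. Since $d<N$, we have $n\rho^N\to0$, so for large $n$ the domain contains $n$ disjoint closed balls of radius $\rho$. The sum of the corresponding solutions has energy $c$. These sums are distinct, because their $L^s$-norms $(n\rho^\tau)^{1/s}\|u\|_s$ increase with $n$.

2) For $p\leq2^*-1$, the level $L_p$ is achieved by \cite[Proposition 1.2]{ST22}. For $p>2^*-1$ it is zero, while nontrivial solutions have positive energy.

3) For $p<2^*-1$ a solution is obtained by minimizing the Sobolev quotient, and for $p>2^*-1$ by part 1. For $p=2^*-1$, weak solutions are classical by \cite{BK79}, and they vanish by Pohozaev's identity and unique continuation.
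\end{proof}

\begin{remark}\label{rem:threshold}
A compactly supported weak solution in $L^t$ vanishes if $t\geq\min\{\frac{N(p-1)}2,\frac{3p+1}2\}$. For $t=\frac{N(p-1)}2$ it is bounded by \cite{BK79}. For $t=\frac{3p+1}2$ we have $D^2u\in L^{t/p}$ and, by interpolation, $\nabla u\in L^{2t/(p+1)}$. These two exponents are conjugate, which justifies testing the equation with $x\cdot\nabla u$. We do not know whether Theorem \ref{th:main} holds for every $s$ below this threshold.
\end{remark}

\subsection{Solutions with a small singular set}

The spheres in the singular set come from the accumulation of defects. We avoid them by keeping only finitely many defects at each step. Let $\cZ\subset C^1(\overline\Omega)$ be the space of functions in $W^{2,2N}(\Omega)$ which satisfy the chosen boundary condition.

\begin{lemma}\label{lem:finite}
Let $u\in\cZ$ with $\Delta u\in L^\infty(\Omega)$, and let $\cB$ be a system of defects of size $\sigma$ for $u$ in $\Omega$. There is $z\in\cZ$ of arbitrarily small norm, with $\Delta z\in L^\infty(\Omega)$, such that a finite subfamily of $\cB$ is a system of defects of size $2\sigma$ for $u+z$ in $\Omega$.
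\end{lemma}
\begin{proof}
We may assume that $\cB=\{B^1,B^2,\dots\}$ is infinite. The operator $\Delta+f'(u):\cZ\to L^{2N}(\Omega)$ has a finite-dimensional kernel $\cK$, and its range consists of the functions orthogonal to $\cK$. By unique continuation, the form $\psi\mapsto\int_{\frac12B^1}\psi^2$ is positive definite on $\cK$. Hence the $C^1$ map
\[
\cZ\times\cK\to L^{2N}(\Omega),\qquad(z,\psi)\mapsto E(u+z)+\psi1_{\frac12B^1},
\]
has a surjective derivative at $(0,0)$, with finite-dimensional kernel. The functions $g_J=E(u)1_{B^1\cup\dots\cup B^J}$ converge to $E(u)$ in $L^{2N}(\Omega)$. By the implicit function theorem, for large $J$ there are $(z_J,\psi_J)\to(0,0)$ such that
\[
E(u+z_J)=g_J-\psi_J1_{\frac12B^1}.
\]
In particular, $\Delta z_J$ is bounded. If $J$ is large, then $[u+z_J]_{B^j}\leq\sigma+C_\Omega(\|z_J\|_{C^1}+\|\psi_J\|_\infty)\leq2\sigma$ for all $j\leq J$.
\end{proof}

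\begin{proof}[Proof of Theorem \ref{th:small}]
Take the function $u_0$ from the proof of Proposition \ref{prop:glue}, with $v=\zeta U_0$, and rescale it so that it is supported in a small ball $\overline B_\rho(x_0)\subset\Omega$. We run the same iteration, but before the $n$-th step we add a function $z_n$ given by Lemma \ref{lem:finite}, with $\|z_n\|_\cZ\leq2^{-n}\rho$. Only finitely many defects then remain, and we denote the union of their closures by $K_n$. Proposition \ref{prop:step} applies to each of them. Since only finitely many corrections are added, the new function again satisfies the assumptions of Lemma \ref{lem:finite}.

As before, the sequence converges in $L^s(\Omega)$ to a distributional solution $u$, and $\|u\|_s\leq C_\Omega(\rho^{\tau/s}+\rho)$. The compact sets $K_n$ are nested, and $\Sigma=\bigcap_nK_n$ satisfies $\mathcal H^\tau(\Sigma)=0$, where $\tau<d$. In $\overline\Omega\setminus K_n$, the function $u$ coincides with $u_n+\sum_{i\geq n}z_i\in\cZ$. By Schauder estimates, $u\in C^2(\overline\Omega\setminus\Sigma)$, and $u$ satisfies the boundary condition. By the observation after Proposition \ref{prop:glue}, $u$ is a weak solution.

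Finally, $u$ is continuous near $x_0$ and $u(x_0)=\rho^{-a}+O(\rho)$, so $u\neq0$ for small $\rho$. Letting $\rho\to0$, we obtain solutions whose energies tend to zero.
\end{proof}

\subsection{Nowhere bounded solutions}

\begin{proof}[Proof of Theorem \ref{th:wild}]
Let $\cS$ be the set of distributional solutions in $L^s(\R^N)$ which have compact support in $\Omega$ and are $C^2$ outside a closed null set. Let $\overline\cS$ be its closure in $L^s$. For $u,u'\in\cS$,
\[
\int|\nabla(u-u')|^2=\int\big(f(u)-f(u')\big)(u-u').
\]
So a sequence in $\cS$ which converges in $L^s$ also converges in $H^1_0(\Omega)$, and the elements of $\overline\cS$ are weak solutions of both \eqref{N} and \eqref{Dir}.

For a ball $B\subset\Omega$ and $n\in\mathbb N$, the two sets
\[
\mathcal O^\pm_{B,n}=\{u\in\overline\cS:\ \operatorname{ess\,sup}_B(\pm u)>n\}
\]
are open in $\overline\cS$. We claim that they are dense. Let $u\in\cS$ and let $x_0\in B$ be a point near which $u$ is $C^2$. As $\rho\to0$, the functions $v=\pm\zeta U_0+(1-\zeta)u_{x_0,\rho}$ stay bounded in $C^2(\overline B_2)$. We apply Proposition \ref{prop:glue} to $v$ and scale back. This gives $u'\in\cS$ which equals $u$ outside $B_\rho(x_0)$, is continuous near $x_0$, and satisfies
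\[
u'(x_0)=\pm\rho^{-a},\qquad\|u'-u\|_s^s\leq C\rho^\tau.
\]
The claim follows. By Baire's theorem, the intersection of the sets $\mathcal O^\pm_{B,n}$, over both signs, all $n$, and all balls with rational centre and radius, is dense in $\overline\cS$. Any of its elements has the required properties.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AKW} W. Ao, S. Katayama, and J. Wei. Boundary singularities for the Lane-Emden equation. arXiv:2611.09221, 2026.

\bibitem{BK79} H. Brezis and T. Kato. Remarks on the Schr\"odinger operator with singular complex potentials. \emph{J. Math. Pures Appl.} 58 (1979), 137--151.

\bibitem{CR80} R. R. Coifman and R. Rochberg. Representation theorems for holomorphic and harmonic functions in $L^p$. \emph{Ast\'erisque} 77 (1980), 11--66.

\bibitem{CS03} A. Colesanti and P. Salani. The Brunn-Minkowski inequality for $p$-capacity of convex bodies. \emph{Math. Ann.} 327 (2003), 459--479.

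\bibitem{CK91} M. Comte and M. C. Knaap. Existence of solutions of elliptic equations involving critical Sobolev exponents with Neumann boundary condition in general domains. \emph{Differential Integral Equations} 4 (1991), 1133--1146.

\bibitem{dPMP07} M. del Pino, M. Musso, and F. Pacard. Boundary singularities for weak solutions of semilinear elliptic problems. \emph{J. Funct. Anal.} 253 (2007), 241--272.

\bibitem{FWZ} H. Fu, W. Wang, and Z. Zhang. Quantitative stratification and sharp regularity estimates for supercritical semilinear elliptic equations. arXiv:2408.06726, 2024.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio. \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}. Oxford University Press, 1993.

\bibitem{Lew77} J. L. Lewis. Capacitary functions in convex rings. \emph{Arch. Rational Mech. Anal.} 66 (1977), 201--224.

\bibitem{Luk66} J. C. Luke. A perturbation method for nonlinear dispersive wave problems. \emph{Proc. Roy. Soc. London Ser. A} 292 (1966), 403--412.

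\bibitem{MP96} R. Mazzeo and F. Pacard. A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis. \emph{J. Differential Geom.} 44 (1996), 331--370.

\bibitem{Ota88} M. \^Otani. Existence and nonexistence of nontrivial solutions of some nonlinear degenerate elliptic equations. \emph{J. Funct. Anal.} 76 (1988), 140--159.

\bibitem{Pac93} F. Pacard. Partial regularity for weak solutions of a nonlinear elliptic equation. \emph{Manuscripta Math.} 79 (1993), 161--172.

\bibitem{PST} A. Pistoia, A. Salda\~na, and H. Tavares. Existence of solutions to a slightly supercritical pure Neumann problem. \emph{SIAM J. Math. Anal.} 55 (2023); arXiv:2209.02113.

\bibitem{Poh65} S. I. Pohozaev. Eigenfunctions of the equation $\Delta u+\lambda f(u)=0$. \emph{Soviet Math. Dokl.} 6 (1965), 1408--1411.

\bibitem{Riv95} T. Rivi\`ere. Everywhere discontinuous harmonic maps into spheres. \emph{Acta Math.} 175 (1995), 197--226.

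\bibitem{ST18} A. Salda\~na and H. Tavares. Least energy nodal solutions of Hamiltonian elliptic systems with Neumann boundary conditions. \emph{J. Differential Equations} 265 (2018), 6127--6165.

\bibitem{ST22} A. Salda\~na and H. Tavares. On the least-energy solutions of the pure Neumann Lane-Emden equation. \emph{NoDEA Nonlinear Differential Equations Appl.} 29 (2022); arXiv:2101.07707.

\bibitem{SZ} L. Song and W. Zou. Boundary singularities for weak solutions of semilinear elliptic problems throughout the subcritical range. arXiv:2611.19971, 2026.

\bibitem{Tol84} P. Tolksdorf. Regularity for a more general class of quasilinear elliptic equations. \emph{J. Differential Equations} 51 (1984), 126--150.

\bibitem{Whi65} G. B. Whitham. Non-linear dispersive waves. \emph{Proc. Roy. Soc. London Ser. A} 283 (1965), 238--261.

\end{thebibliography}

\end{document}
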